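\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[T1]{fontenc}
\usepackage{lmodern}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Q}{\mathcal{Q}}
\renewcommand{\S}{\mathcal{S}}
\renewcommand{\L}{\mathcal{L}}
\newcommand{\vect}[1]{\overrightarrow{#1}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\mn}[1]{\langle #1\rangle}

\begin{document}

\title{Balance and discrete spectrum of $S$-adic words\\ of complexity $2n+1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
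\maketitle

\begin{abstract}
A minimal shift on three letters with rationally independent letter frequencies has at least $2n+1$ factors of length $n$, and it is dendric when it reaches this bound. We consider arbitrary ergodic $S$-adic systems of invertible substitutions generating ternary dendric shifts, under the usual integrability condition. We prove that either almost every shift comes from an interval exchange, or the second Lyapunov exponent is negative and almost every shift is balanced and is a natural coding of a translation of the two-dimensional torus. Neither a Pisot condition nor a coincidence condition is assumed. We give a deterministic version for all linearly recurrent ternary dendric shifts, whose discrepancy is always at most logarithmic. On $d$ letters, we prove that the extreme Lyapunov exponents satisfy $\lambda_1+\lambda_d\geq0$, with equality only for interval exchanges.
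\end{abstract}

\section{Introduction}

Sturmian words have the smallest possible factor complexity, they are balanced, and they code the irrational rotations of the circle. The usual way to look for such words on three letters is to start from a two-dimensional continued fraction algorithm, to replace its matrices by substitutions $\sigma_0,\sigma_1,\dots$, and to study the factors of the words
\[
\sigma_0\sigma_1\cdots\sigma_k(a).
\]
They form the language of an $S$-adic shift \cite{BD}. Three questions then arise: its complexity, its balance, and whether it codes a translation of the torus.

Berth\'e and Labb\'e \cite{BL} proved the complexity bound $p(n)\leq\frac52n+1$ for the Arnoux-Rauzy-Poincar\'e algorithm. From this bound and a theorem of Boshernitzan \cite{Bos} they deduced that the algorithm converges weakly. They left open the study of balance, which is tied to a much stronger form of convergence: the \emph{Pisot condition}, namely the negativity of the second Lyapunov exponent. This condition has been established one algorithm at a time, by estimates on the matrices. See \cite{AD,DHS13} for the Brun and Arnoux-Rauzy algorithms and \cite{CLL} for Cassaigne's algorithm. The general theorems on codings of toral translations in \cite{BST19,BST23,PFN} take the Pisot condition as a hypothesis. For a given set of substitutions they also need a second hypothesis, such as a coincidence condition or a periodic directive sequence with discrete spectrum.

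We show that, when the complexity is minimal, it essentially answers the two other questions. A minimal shift on $d$ letters with rationally independent letter frequencies satisfies $p(n)\geq(d-1)n+1$ \cite{Tij}. In case of equality it is \emph{dendric} \cite{And}: the extension graphs of all its factors are trees. Dendric shifts include the Arnoux-Rauzy shifts, the shifts of \cite{CLL}, and the codings of regular interval exchanges. Each minimal dendric shift is generated by substitutions that are \emph{invertible} as endomorphisms of the free group \cite{BDDb}, and the ternary ones are described in \cite{GLL}. Three-interval exchanges have second exponent zero and are typically weakly mixing \cite{KS}, so they have to be set apart. Our main result says that interval exchanges are the only obstruction.

We call \emph{dendric measure} an ergodic, log-integrable measure on sequences $s$ of invertible substitutions such that almost every $s$ is primitive and generates a dendric shift $X_s$. A shift on $d$ letters is of \emph{interval type} if its first return map to some cylinder is an exchange of $d$ intervals, flips being allowed. Precise definitions are in Section~\ref{sec:prelim}.

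\begin{theorem}[\bf Balance and Coding]\label{thm:main}
Let $\nu$ be a dendric measure on three letters. Then one of the following holds.
\begin{enumerate}[\rm (a)]
\item For $\nu$-almost every $s$, the shift $X_s$ is of interval type.
\item The second Lyapunov exponent is negative and, for $\nu$-almost every $s$, the shift $X_s$ is balanced and is a natural coding of a minimal translation of the two-dimensional torus. In particular it has purely discrete spectrum.
\end{enumerate}
\end{theorem}

Some Arnoux-Rauzy shifts are unbalanced \cite{CFZ} or even weakly mixing \cite{CFM}, so the words ``almost every'' cannot simply be deleted. They can be replaced by linear recurrence, which plays the role of bounded partial quotients.

\begin{theorem}[\bf Linearly Recurrent Shifts]\label{thm:LR}
Let $X$ be a linearly recurrent dendric shift on three letters. Then its factors of length $n$ have discrepancy $O(\log n)$. Furthermore, either some limit of derived shifts of $X$ is of interval type, or $X$ is balanced and is a natural coding of a minimal translation of the two-dimensional torus.
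\end{theorem}

Both results come from an inequality that holds on every alphabet.

\begin{theorem}[\bf Lyapunov Exponents]\label{thm:lyap}
Let $\nu$ be a dendric measure on $d\geq2$ letters, with Lyapunov exponents $\lambda_1\geq\dots\geq\lambda_d$. Then $\lambda_1+\lambda_d\geq0$. If equality holds, then $\nu$-almost every $X_s$ is of interval type.
\end{theorem}

The proofs compare a product of substitutions with its inverse in the free group. Say that two floors of the associated Rokhlin towers are in contact if they contain points with the same past or the same future. In a dendric shift this contact graph is connected, and its diameter controls the length of the inverse. The diameter is exponentially smaller than the number of floors, unless the contact graphs are paths, in which case we find an interval exchange. On three letters, a short inverse gives both balance and the tiling property of the Rauzy fractal.

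Two earlier lines of work are behind this. Handel and Mosher \cite{HM} proved that a parageometric automorphism of a free group expands strictly more than its inverse. Theorem~\ref{thm:lyap} is an $S$-adic counterpart of their theorem, and we claim no novelty for the powers of a single substitution. Our contact graphs are finite versions of the compact trees of Coulbois, Hilion and Lustig \cite{CHL}. Secondly, the idea that the inverse automorphism describes the boundary of the patches generated by a dual substitution \cite{AI} comes from \cite{SAI,Ei}; see also \cite{ABHS}.

Section~\ref{sec:prelim} gathers the definitions and the published results that we use. In Section~\ref{sec:contact} we introduce contact graphs and bound the length of inverse substitutions. Theorem~\ref{thm:lyap} is proved in Section~\ref{sec:lyap}, and Theorems~\ref{thm:main} and~\ref{thm:LR} in Section~\ref{sec:three}. Two auxiliary lemmas are proved in the appendix.

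\section{Dendric $S$-adic systems}\label{sec:prelim}

\subsection{Shifts, balance and natural codings}

Let $\A=\{1,\dots,d\}$ with $d\geq2$, and let $S$ be the shift map on $\A^\ZZ$. All our shifts $X\subset\A^\ZZ$ are minimal and use every letter. We write $\L_n(X)$ for the set of factors of length $n$, $p(n)$ for its cardinality, and $\L(X)$ for the set of all factors. A \emph{central cylinder} is a set
\[
\{x\in X: x_i\cdots x_{j-1}=w\},\qquad w\in\L(X),\quad i\leq0\leq j .
\]
The empty word gives $X$ itself. For a letter $a$ we put $[a]=\{x: x_0=a\}$, and for $w\in\L_3(X)$ we put $[w]=\{x: x_{-1}x_0x_1=w\}$.

Let $\mu$ be an invariant probability measure on $X$ and $\alpha=(\mu[a])_{a\in\A}$ its frequency vector. The map
\[
\pi(v)=v-(v_1+\dots+v_d)\,\alpha
\]
projects $\RR^d$ along $\alpha$ onto the hyperplane $H$ of vectors with zero sum. The \emph{discrepancy} of a word $u$ is $\|\pi(\vect u)\|_\infty$, where $\vect u$ is the abelianized vector of $u$. Its supremum over $\L(X)$ is denoted by $\disc(X)$. The shift is \emph{balanced} if $\disc(X)<\infty$; then $\alpha$ does not depend on $\mu$. We write $e_a$ for the canonical basis vectors and $\Lambda=H\cap\ZZ^d$.

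\begin{definition}[\bf Natural coding]
A shift $X$ is a \emph{natural coding} of the translation by $\pi(e_1)$ on the torus $H/\Lambda$ if there is a continuous map $f:X\to H$ with $f(Sx)=f(x)+\pi(e_{x_0})$ such that:
\begin{enumerate}[\rm (i)]
\item each set $R_a=f([a])$ is the closure of its interior and has a boundary of measure zero;
\item the sets $R_a+z$, for $a\in\A$ and $z\in\Lambda$, tile $H$;
\item $f \bmod\Lambda$ is a measure-theoretic isomorphism between $(X,S,\mu)$ and the translation.
\end{enumerate}
\end{definition}

\subsection{Dendric shifts}

For $w\in\L(X)$ and $m,n\geq1$, let $E_{m,n}(w)$ be the following bipartite graph. Its left vertices are the words $u$ of length $m$ with $uw\in\L(X)$. Its right vertices are the words $v$ of length $n$ with $wv\in\L(X)$. It has an edge $(u,v)$ when $uwv\in\L(X)$. The shift is \emph{dendric} if the \emph{extension graph} $E_{1,1}(w)$ is a tree for every $w\in\L(X)$, including the empty word. Then $p(n)=(d-1)n+1$, and in particular $X$ has no periodic point. The following converse is due to Andrieu and Cassaigne \cite{And}. We recall a proof in the appendix.

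\begin{lemma}[\bf Minimal complexity]\label{lem:AC}
If $p(n)=(d-1)n+1$ for all $n$ and the coordinates of $\alpha$ are rationally independent, then $X$ is dendric.
\end{lemma}

A \emph{return word} to $w$ is a word $r$ such that $rw\in\L(X)$ starts with $w$ and contains exactly two occurrences of $w$. Coding the points of $X$ by their successive return words gives the \emph{derived shift} of $X$ with respect to $w$. For the empty word this is $X$. We use two results on a dendric shift $X$:
\begin{itemize}
\item the return words to any factor form a basis of the free group on $\A$, so that there are $d$ of them \cite{BDDa};
\item every derived shift of $X$ is dendric \cite{BDDb}.
\end{itemize}
A central cylinder $Z$ with word $w$ is partitioned into $d$ central cylinders $Z_r$ with words $rw$. The first return map to $Z$ equals $S^{|r|}$ on $Z_r$.

\begin{definition}[\bf Interval type]
A dendric shift is of \emph{interval type} if there are a central cylinder $Z$ and a continuous map $\varphi$ from $Z$ onto an interval, one-to-one outside a countable set, with the following property. The sets $\varphi(Z_r)$ are intervals with disjoint interiors, and $\varphi\circ S^{|r|}=\psi_r\circ\varphi$ on $Z_r$ for some isometry $\psi_r$ of $\RR$.
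\end{definition}

The shift $X$ is \emph{linearly recurrent} if there is $K$ such that $|r|\leq K|w|$ for all return words $r$ to all non-empty factors $w$. A sequence of shifts $Y_k$ has \emph{limit} $Y$ if, for each $n$, one has $\L_n(Y_k)=\L_n(Y)$ for large $k$.

\subsection{Invertible substitutions}

A substitution $\tau$ on $\A$ is \emph{invertible} if it extends to an automorphism of the free group on $\A$. Its incidence matrix, with columns $\vect{\tau(b)}$, then has determinant $\pm1$. The length of an element of the free group is that of its reduced word. We put
\[
\|\tau\|=\sum_a|\tau(a)|,\qquad \mn\tau=\min_a|\tau(a)|,\qquad |\tau^{-1}|=\max_a|\tau^{-1}(a)|,
\]
\[
\rho(\tau)=\frac{\|\tau\|}{\mn\tau},\qquad q(\tau)=\frac{|\tau^{-1}|}{\mn\tau}.
\]
The ratio $q$ is the main quantity of this paper. As $|(\tau\tau')^{-1}|\leq|\tau^{-1}|\,|\tau'^{-1}|$ and $\mn{\tau\tau'}\geq\mn\tau\mn{\tau'}$, it satisfies
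\begin{equation}\label{eq:qsub}
q(\tau\tau')\leq q(\tau)\,q(\tau').
\end{equation}

An automorphism of the free group induces bijections of the sets of right-infinite and of left-infinite reduced words \cite{Coo}. We also need the bounded cancellation lemma with its explicit constant. The statement below is \cite[Lemma~3.1]{BFH} applied to the rose whose petal $a$ has length $|\tau(a)|$.

\begin{lemma}[\bf Bounded cancellation]\label{lem:BCC}
Let $\tau$ be an invertible substitution and let $U,U'\in\A^*$ be non-empty. If $U$ and $U'$ have distinct last letters, every common suffix of $\tau(U)$ and $\tau(U')$ has length at most $\|\tau\|$. The same holds for first letters and prefixes.
\end{lemma}

We say that $X$ is the \emph{image} of a shift $Y$ under $\tau$ if $X=\bigcup_jS^j\tau(Y)$. Suppose this is the case, with $\tau$ invertible and $X$ aperiodic. Since the incidence matrix has full rank, \cite[Theorem~3.1]{BSTY} shows that each $x\in X$ is uniquely of the form
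\begin{equation}\label{eq:rec}
x=S^j\tau(y),\qquad y\in Y,\quad 0\leq j<|\tau(y_0)|.
\end{equation}
The sets $S^j\tau([b])$ with $0\leq j<|\tau(b)|$ thus form a clopen partition of $X$. We call them \emph{floors}. There are $\|\tau\|$ of them.

\subsection{Directive sequences}

Let $\S$ be the countable set of invertible substitutions on $\A$, and let $\Sigma$ be the shift map on $\S^\NN$. For $s=(\sigma_k)\in\S^\NN$, put $\sigma_{[k,l)}=\sigma_k\cdots\sigma_{l-1}$ and let $M_{[k,l)}$ be its matrix. The sequence $s$ is \emph{primitive} if for each $k$ some $M_{[k,l)}$ is positive. The factors of the words $\sigma_{[0,l)}(a)$ then form the language of a minimal shift $X_s$. We write $X^{(k)}=X_{\Sigma^ks}$. The shift $X_s$ is the image of $X^{(k)}$ under $\sigma_{[0,k)}$.

\begin{definition}[\bf Dendric measure]
A \emph{dendric measure} is an ergodic $\Sigma$-invariant probability measure $\nu$ on $\S^\NN$ such that $\int\log\|\sigma_0\|\,d\nu<\infty$ and such that, for $\nu$-almost every $s$, the sequence $s$ is primitive and $X_s$ is dendric.
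\end{definition}

The Lyapunov exponents of $\nu$ have sum zero, and almost surely
\[
\lambda_1=\lim_k\tfrac1k\log\|M_{[0,k)}\|,\qquad \lambda_d=-\lim_k\tfrac1k\log\|M_{[0,k)}^{-1}\|.
\]
Since $\S$ is countable, some finite block of substitutions with positive product matrix has positive probability. It occurs infinitely often in almost every $s$. The cones $M_{[k,l)}\RR^d_+$ then shrink to a half-line as $l\to\infty$, so every $X^{(k)}$ is uniquely ergodic \cite{BD}. We call $s$ \emph{regular} if it is primitive and all the $X^{(k)}$ are dendric and uniquely ergodic. Thus almost every $s$ is regular.

The next lemma is Durand's construction \cite{Dur} applied to a dendric shift. Details are in the appendix. A substitution is \emph{proper} if all images of letters have the same first letter and the same last letter.

\begin{lemma}\label{lem:LR}
Let $X$ be dendric and linearly recurrent. Then $X=X_s$, where $s$ takes finitely many values, all invertible, proper and with positive matrices. Moreover, each $X^{(k)}$ is a derived shift of $X$.
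\end{lemma}

\section{Contact graphs and inverse substitutions}\label{sec:contact}

\subsection{Linked sets}

\begin{definition}[\bf Neighbours, contact, linked set]
Two points $x,x'\in X$ are \emph{neighbours} if $x_n=x'_n$ for all $n<0$, or if $x_n=x'_n$ for all $n\geq0$. Two disjoint sets are \emph{in contact} if a point of one is a neighbour of a point of the other. This defines the \emph{contact graph} of a partition. A clopen set is \emph{linked} if it cannot be split into two non-empty clopen sets that are not in contact.
\end{definition}

The contact graph of any clopen partition of a linked set is connected. Note also that two points of a central cylinder with word $w$ are neighbours exactly when they agree to the left of $w$ or to the right of $w$.

\begin{lemma}\label{lem:linked}
In a dendric shift, every central cylinder is linked.
\end{lemma}

\begin{proof}
We first check that all the graphs $E_{m,n}(w)$ are connected, a fact from \cite{BDDa}. The graph $E_{m+1,1}(w)$ is obtained from $E_{m,1}(w)$ by replacing the star of each left vertex $u$ with the connected graph $E_{1,1}(uw)$, which has the same right vertices. Hence all the $E_{m,1}(w)$ are connected. Likewise, $E_{m,n+1}(w)$ is obtained from $E_{m,n}(w)$ by replacing the star of each right vertex $v$ with $E_{m,1}(wv)$.

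Suppose now that a central cylinder with word $w$ is split into non-empty clopen sets $U$ and $V$ that are not in contact. By compactness there is $m$ such that no point of $U$ shares with a point of $V$ the $m$ letters preceding $w$, or the $m$ letters following $w$. The edges of $E_{m,m}(w)$ that come from $U$ and those that come from $V$ then have no vertex in common. This contradicts connectedness.
\end{proof}

\subsection{The length of the inverse}

In this subsection $X$ is dendric and is the image of a shift $Y$ under an invertible substitution $\tau$. For $x$ written as in \eqref{eq:rec}, let $P(x)$ be the prefix of length $j$ of $\tau(y_0)$, and put
\[
g(x)=\tau^{-1}(P(x)).
\]
This element of the free group depends only on the floor containing $x$. It changes little between neighbours.

\begin{lemma}\label{lem:step}
If $x$ and $x'$ are neighbours, then $|g(x)g(x')^{-1}|\leq4\rho(\tau)$.
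\end{lemma}

\begin{proof}
Let $y,y'$ be given by \eqref{eq:rec}. Put $P=P(x)$, $P'=P(x')$ and $h=g(x)g(x')^{-1}$. Then $\tau(h)=PP'^{-1}$, and $|P|,|P'|<\|\tau\|$.

Suppose first that $x$ and $x'$ have the same future $z=x_0x_1\cdots$. Then $\tau(y_0y_1\cdots)=Pz$ and $\tau(y'_0y'_1\cdots)=P'z$. Since $\tau$ is injective on infinite reduced words, $y_0y_1\cdots=h\cdot y'_0y'_1\cdots$. Hence the reduced form of $h$ is $UU'^{-1}$, where $U$ is a prefix of $y_0y_1\cdots$ and $U'$ is a prefix of $y'_0y'_1\cdots$. Let
\[
v=P^{-1}\tau(U)=P'^{-1}\tau(U').
\]
As $P$ is a proper prefix of $\tau(y_0)$, the element $v$ is a non-empty positive word if and only if $U$ is non-empty. The same is true of $U'$. So either $h=1$, or $U$ and $U'$ are non-empty with distinct last letters and $v$ is a common suffix of their images. In the latter case Lemma~\ref{lem:BCC} gives $|v|\leq\|\tau\|$. Thus $\tau(U)$ and $\tau(U')$ have length at most $2\|\tau\|$.

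Suppose next that $x$ and $x'$ have the same past. Then $\tau(\cdots y_{-2}y_{-1})P=\tau(\cdots y'_{-2}y'_{-1})P'$, so that $\cdots y_{-2}y_{-1}\cdot h=\cdots y'_{-2}y'_{-1}$. The reduced form of $h$ is therefore $U^{-1}U'$ with $U,U'\in\A^*$, and $\tau(U)P=\tau(U')P'$. The shorter of $\tau(U)$ and $\tau(U')$ is a prefix of both. It is empty or, by Lemma~\ref{lem:BCC}, of length at most $\|\tau\|$. The longer one exceeds it by less than $\|\tau\|$.

In both cases $|U|,|U'|\leq2\|\tau\|/\mn\tau$.
\end{proof}

\begin{proposition}[\bf Length of the inverse]\label{prop:inverse}
Consider a clopen partition of $X$ that refines the partition into floors. If any two of its members are joined in the contact graph by a path with at most $D$ vertices, then
\[
|\tau^{-1}|\leq8\rho(\tau)D .
\]
In particular, one always has $q(\tau)\leq8\rho(\tau)^2$.
\end{proposition}

\begin{proof}
The map $g$ is constant on each member of the partition, and it equals $1$ on those contained in $\tau(Y)$. Following a path to such a member and using Lemma~\ref{lem:step}, we get $|g(x)|\leq4\rho(\tau)(D-1)$ for all $x$.

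Let $a\in\A$ and $x\in[a]$. Either $P(Sx)=P(x)a$, and then $\tau^{-1}(a)=g(x)^{-1}g(Sx)$; or $\tau(y_0)=P(x)a$, and then $\tau^{-1}(a)=g(x)^{-1}y_0$. This proves the first bound.

For the second one, take the partition into floors. Its contact graph is connected by Lemma~\ref{lem:linked}, so we may take $D=\|\tau\|$.
\end{proof}

\section{Proof of Theorem~\ref{thm:lyap}}\label{sec:lyap}

The last bound is wasteful unless a shortest path has to visit almost every floor. We now measure this waste and show that it accumulates from one level to the next.

\subsection{Atoms and their paths}

Let $s$ be regular, let $X=X_s$, and let $\mu$ and $\mu_k$ be the invariant measures of $X$ and $X^{(k)}$. Put $\tau=\sigma_{[0,k)}$. An \emph{atom of level $k$ and type $w$} is a set
\[
S^j\tau([w]),\qquad w=w_{-1}w_0w_1\in\L_3(X^{(k)}),\quad 0\leq j<|\tau(w_0)|.
\]
The following properties come from \eqref{eq:rec}.
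\begin{enumerate}[\rm ({A}1)]
\item The atoms of level $k$ form a clopen partition of $X$ that refines the floors. The word $x_{-m}\cdots x_m$ is constant on each of them when $m\leq\mn\tau$. In particular, each atom lies in a cylinder $[w]$ with $w\in\L_3(X)$.
\item The map $S^j\tau$ is a homeomorphism from $[w]$ onto the atom, and it sends neighbours to neighbours. It sends the atoms of level $l$ of $X^{(k)}$ contained in $[w]$ onto the atoms of level $k+l$ of $X$ contained in $S^j\tau([w])$.
\item This map multiplies measures by $\big(\sum_b\mu_k[b]\,|\tau(b)|\big)^{-1}$, a constant which is at least $1/\|\tau\|$.
\end{enumerate}

\begin{definition}
Let $\delta_k(s)$ be the least number $\delta$ with the following property. For every $w\in\L_3(X)$, any two atoms of level $k$ in $[w]$ are joined by a path of atoms of level $k$ in $[w]$, consecutive ones being in contact, whose union has measure at most $\delta\,\mu[w]$.
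\end{definition}

By Lemma~\ref{lem:linked}, we have $0<\delta_k(s)\leq1$.

\begin{lemma}\label{lem:sub}
For all $k$ and $l$, one has $\delta_{k+l}(s)\leq\delta_k(s)\,\delta_l(\Sigma^ks)$.
\end{lemma}

\begin{proof}
Let $B,B'\subset[w]$ be atoms of level $k+l$. Join the atoms of level $k$ that contain them by a path $C_1,\dots,C_n$ in $[w]$ of total measure at most $\delta_k(s)\mu[w]$. For each $i<n$, choose neighbours in $C_i$ and $C_{i+1}$. They lie in atoms $B'_i\subset C_i$ and $B_{i+1}\subset C_{i+1}$ of level $k+l$, which are in contact. Put $B_1=B$ and $B'_n=B'$. By (A2) and (A3), we can join $B_i$ to $B'_i$ inside $C_i$ by a path of measure at most $\delta_l(\Sigma^ks)\mu(C_i)$. It remains to concatenate these paths.
\end{proof}

\subsection{Linear shifts}

For $w\in\L_3(X)$ and $m\geq1$, let $\Q_m(w)$ be the partition of $[w]$ according to the word $x_{-m}\cdots x_m$. Its members are linked.

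\begin{definition}[\bf Linear shift]
A dendric shift is \emph{linear} if the contact graph of $\Q_m(w)$ is a path for all $w\in\L_3(X)$ and all $m\geq1$.
\end{definition}

\begin{lemma}\label{lem:strict}
Let $s$ be regular. If $X^{(k)}$ is not linear for infinitely many $k$, then $\delta_n(s)<1$ for some $n$.
\end{lemma}

\begin{proof}
By primitivity, we can choose $k$ such that $X^{(k)}$ is not linear and each word $\sigma_{[0,k)}(b)$ contains all of $\L_3(X)$. Then every cylinder $[w]$ with $w\in\L_3(X)$ contains atoms of level $k$ of every type.

Choose $w'\in\L_3(X^{(k)})$ and $m$ such that the contact graph of $\Q_m(w')$ is not a path. By (A1), for $l$ large the atoms of level $l$ of $X^{(k)}$ contained in $[w']$ refine $\Q_m(w')$. Let $\Gamma$ be their contact graph. If $\Gamma$ were a path, each member of $\Q_m(w')$, being linked, would be a subpath, and the contact graph of $\Q_m(w')$ would be a path. So $\Gamma$ is connected and is not a path. A shortest path has no chord. Hence every shortest path of $\Gamma$ omits a vertex.

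Now repeat the construction of Lemma~\ref{lem:sub} inside a cylinder $[w]$, and let $C\subset[w]$ be an atom of level $k$ and type $w'$. Either $C$ is not one of the $C_i$, or we can cross it along the image of a shortest path of $\Gamma$. In both cases an atom of level $k+l$ is omitted. Atoms have positive measure and are finite in number, so $\delta_{k+l}(s)<1$.
\end{proof}

\begin{lemma}\label{lem:IET}
A linear shift is of interval type.
\end{lemma}

\begin{proof}
Fix $w\in\L_3(X)$, and put $Z=[w]$ and $\Q_m=\Q_m(w)$. Let $\mu$ be an invariant measure. It has full support and no point mass.

Each member of $\Q_m$ is linked, so it is a union of consecutive members of the path $\Q_{m+1}$. We can therefore orient all these paths consistently. Cut the interval $[0,\mu(Z)]$ into closed intervals of lengths $\mu(C)$, for $C\in\Q_m$, in this order. These subdivisions are nested and their mesh tends to zero. They define a continuous surjection $\varphi:Z\to[0,\mu(Z)]$, which is one-to-one outside the countable set of points sent to endpoints.

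A linked clopen set $C\subset Z$ is a union of consecutive members of $\Q_m$ for large $m$. Hence $\varphi(C)$ is an interval of length $\mu(C)$. Two disjoint linked clopen subsets of $Z$ are in contact if and only if their intervals have a common endpoint.

Let $r$ be a return word to $w$ and put $T=S^{|r|}$. Both $Z_r$ and $TZ_r$ are central cylinders with word $rw$, contained in $Z$. The map $T:Z_r\to TZ_r$ preserves the measure and the relation of being neighbours. So it sends the consecutive members of $\Q_m$ that make up $Z_r$ to linked sets whose intervals are consecutive and have the same lengths. For each large $m$, one of the two isometries from $\varphi(Z_r)$ onto $\varphi(TZ_r)$ thus sends $\varphi(C)$ onto $\varphi(TC)$ for all these members $C$. One of them, say $\psi_r$, does so for infinitely many $m$. It satisfies $\varphi\circ T=\psi_r\circ\varphi$ on $Z_r$.
\end{proof}

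\subsection{Exponential decay}

\begin{proposition}\label{prop:gamma}
Let $\nu$ be a dendric measure. The limit
\[
\gamma=\lim_k\tfrac1k\log q(\sigma_{[0,k)})
\]
exists and is constant almost surely, and $\gamma\leq0$. If $\gamma=0$, then almost every $X_s$ is linear.
\end{proposition}

\begin{proof}
Proposition~\ref{prop:inverse} gives $q(\sigma_0)\leq8\|\sigma_0\|^2$ almost surely. So $\gamma$ exists, by \eqref{eq:qsub} and Kingman's subadditive theorem.

The language and the invariant measure of $X_s$ are Borel functions of $s$. By compactness, contact between clopen sets is a countable condition on the language. Hence the functions $\delta_k$ and the property of being linear are Borel. By Lemma~\ref{lem:sub} and Kingman's theorem, $\frac1k\log\delta_k$ converges almost surely to
\[
-\kappa=\inf_{k\geq1}\frac1k\int\log\delta_k\,d\nu\in[-\infty,0].
\]
Suppose that $X_s$ fails to be linear with positive probability. By ergodicity, Lemma~\ref{lem:strict} then applies to almost every $s$. So $\delta_n<1$ with positive probability for some $n$, and $\kappa>0$. It is therefore enough to prove that $\gamma\leq-\kappa$.

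Fix a block of substitutions that has positive probability and whose product $\eta$ has a positive matrix. For a constant $R$, call $k$ \emph{good} if $(\sigma_0,\dots,\sigma_{k-1})$ ends with this block and $\mu_k[w]\geq1/R$ for all $w\in\L_3(X^{(k)})$. If $R$ is large, almost every $s$ has infinitely many good times.

Let $k$ be good and write $\tau=\sigma_{[0,k)}=\tau'\eta$. Then $\mn\tau\geq\|\tau'\|$ and $\|\tau\|\leq\|\tau'\|\,\|\eta\|$, so $\rho(\tau)\leq\|\eta\|$. The cylinders $[w]$, for $w\in\L_3(X_s)$, have a connected contact graph. We follow a simple path in this graph and cross each cylinder as in the definition of $\delta_k$. In this way any two atoms of level $k$ are joined by a path of measure at most $\delta_k(s)$. By (A3), each atom has measure at least $1/(R\|\tau\|)$. So Proposition~\ref{prop:inverse} applies with $D=R\,\delta_k(s)\|\tau\|$, and it gives
\[
q(\sigma_{[0,k)})\leq8R\,\|\eta\|^2\,\delta_k(s).
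\]
Letting $k$ tend to infinity along good times, we obtain $\gamma\leq-\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lyap}]
Let $\tau=\sigma_{[0,k)}$. The columns of $M_{[0,k)}^{-1}$ are the abelianized vectors of the elements $\tau^{-1}(a)$. Their $\ell^1$-norm is at most $|\tau^{-1}|\leq q(\tau)\|\tau\|$. Hence
\begin{equation}\label{eq:lyap}
\lambda_1+\lambda_d\geq-\gamma .
\end{equation}
The theorem follows from Proposition~\ref{prop:gamma} and Lemma~\ref{lem:IET}.
\end{proof}

\section{Balance and natural codings}\label{sec:three}

From now on $d=3$. Lemma~\ref{lem:disc} and Proposition~\ref{prop:coding} below do not require the shifts to be dendric.

Suppose that $X$ is the image of a shift under an invertible substitution $\tau$. We write $M$ for the matrix of $\tau$ and $v_b=Me_b$. The points of $X$ are concatenations of the words $\tau(b)$, so $\alpha=M\beta$ with $\beta\geq0$ and $\sum_b\beta_b|\tau(b)|=1$. In particular
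\begin{equation}\label{eq:beta}
\beta_1+\beta_2+\beta_3\leq1/\mn\tau .
\end{equation}

\subsection{Discrepancy}

\begin{lemma}\label{lem:disc}
With this notation, $\|\pi(v_b)\|_\infty\leq2q(\tau)$ for every letter $b$. Consequently, if $X=X_s$ with $s\in\S^\NN$ primitive and $l\geq1$, every factor of a word $\sigma_{[0,l)}(c)$ has discrepancy at most
\[
4\sum_{k<l}\|\sigma_k\|\,q(\sigma_{[0,k)}).
\]
\end{lemma}

\begin{proof}
The cross product satisfies
\[
v_b\times\alpha=Me_b\times M\beta=\pm(M^{-1})^\top(e_b\times\beta).
\]
The columns of $M^{-1}$ have $\ell^1$-norm at most $|\tau^{-1}|$. With \eqref{eq:beta}, this gives $\|v_b\times\alpha\|_\infty\leq q(\tau)$. For any vector $u$, the coordinate of index $a$ of $\pi(u)$ is $\sum_{c\neq a}(u_a\alpha_c-u_c\alpha_a)$. Up to sign, these two terms are coordinates of $u\times\alpha$. This proves the first claim.

A prefix of $\sigma_{[0,l)}(c)$ is a concatenation that involves, for each $k<l$, at most $\|\sigma_k\|$ words of the form $\sigma_{[0,k)}(b)$. The abelianized vector of a factor is the difference of those of two prefixes. This proves the second claim.
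\end{proof}

\begin{remark}
Together with Proposition~\ref{prop:inverse}, this gives an inequality of Denjoy-Koksma type in every ternary dendric shift. If $r_1,r_2,r_3$ are the return words to any factor, then each of them has discrepancy at most $16\,(|r_1|+|r_2|+|r_3|)^2/\min_i|r_i|^2$.
\end{remark}

\subsection{The area of the Rauzy fractal}

The ratio $q(\tau)$ also bounds the proportion of boundary in a polygonal approximation of the Rauzy fractal. This is what replaces a coincidence condition.

\begin{proposition}[\bf Coding criterion]\label{prop:coding}
Let $s\in\S^\NN$ be primitive, with $X=X_s$ balanced. Suppose that, along some sequence of integers $k$, the ratio $q(\sigma_{[0,k)})$ tends to zero and $\disc(X^{(k)})$ stays bounded. Then the translation by $\pi(e_1)$ on $H/\Lambda$ is minimal, and $X$ is a natural coding of it.
\end{proposition}

\begin{proof}
Let $t$ be an integer linear form with $t(\alpha)=0$. For $\tau=\sigma_{[0,k)}$, the integers $t(v_b)=t(\pi(v_b))$ tend to zero along the sequence, by Lemma~\ref{lem:disc}. So $t=0$. Thus the coordinates of $\alpha$ are rationally independent and the translation is minimal.

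By the Gottschalk-Hedlund theorem, there is a continuous map $f:X\to H$ with $f(Sx)=f(x)+\pi(e_{x_0})$. Put $R_a=f([a])$. We normalize the area on $H$ so that $H/\Lambda$ has area $1$. The parallelogram spanned by $\pi(u)$ and $\pi(u')$ then has area $|\det(u,u',\alpha)|$. We will prove that
\begin{equation}\label{eq:area}
\area(R_a)\leq\alpha_a\qquad\text{for every letter }a.
\end{equation}
Let $C\geq1$ bound $\disc(X^{(k)})$ along the sequence. Fix $k$ in the sequence, and put $\tau=\sigma_{[0,k)}$ and $Y=X^{(k)}$. Let $P_{ab}$ be the set of the vectors $\vect u$ such that $ua$ is a prefix of $\tau(b)$. It has $M_{ab}$ elements.

\medskip
\noindent{\bf Step 1: covering $R_a$.}
Let $f_Y$ be the map analogous to $f$ for the shift $Y$, chosen to vanish at some point. Its values lie in $[-C,C]^3$. The matrix $M$ sends the frequency vector of $Y$ to a multiple of $\alpha$. Hence the continuous function $y\mapsto f(\tau(y))-\pi Mf_Y(y)$ is shift-invariant, and so it is constant. Translating $f$ does not change areas, so we may assume that this constant is zero. Put $W=\pi M([-C,C]^3)$. Then
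\begin{equation}\label{eq:cover}
R_a\subset\bigcup_b\ \bigcup_{u\in P_{ab}}\big(\pi(u)+W\big).
\end{equation}
The set $W$ is convex and symmetric. It is the sum of three segments, and by \eqref{eq:beta}
\[
\area(W)=4C^2(\beta_1+\beta_2+\beta_3)\leq4C^2/\mn\tau .
\]

\medskip
\noindent{\bf Step 2: a polygon of area $\alpha_a$.}
Let $F_1$, $F_2$, $F_3$ be the oriented parallelograms of $\RR^3$ based at the origin and spanned by $(v_2,v_3)$, $(v_3,v_1)$, $(v_1,v_2)$. Consider the $2$-chain
\[
c_a=\sum_b\ \sum_{u\in P_{ab}}(u+F_b).
\]
The projection $\pi(F_b)$ has signed area $(\det M)\beta_b$. So all the projected parallelograms have the same orientation. Let $N_a(\xi)$ be the number of those that contain the point $\xi\in H$. Then
\[
\int N_a=\sum_bM_{ab}\beta_b=\alpha_a .
\]
Up to a fixed sign, $N_a$ is almost everywhere equal to the winding number of the cycle $\pi(\partial c_a)$.

\medskip
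\noindent{\bf Step 3: the cycle $\partial c_a$ has at most $4|\tau^{-1}|$ edges.}
We work in the ring of Laurent polynomials with monomials $z^u$, $u\in\ZZ^3$, where $z^u$ acts on chains as the translation by $u$. The norm of a vector of polynomials is the sum of the absolute values of all its coefficients. Let $J$ be the matrix with entries $J_{ab}=\sum_{u\in P_{ab}}z^u$, and let $J_a$ be its row of index $a$. Let $V$ be the vector with entries $V_b=z^{v_b}-1$. Telescoping along the words $\tau(b)$ gives
\[
V=\sum_{a'}(z^{e_{a'}}-1)\,J_{a'} .
\]
Let $I_b$ be the oriented segment from $0$ to $v_b$. Then $\partial F_1=V_2I_3-V_3I_2$, and similarly for $F_2$ and $F_3$ by cyclic permutation. The vector of coefficients of $I_1,I_2,I_3$ in $\partial c_a$ is therefore
\begin{equation}\label{eq:boundary}
J_a\times V=\sum_{a'\neq a}(z^{e_{a'}}-1)\,J_a\times J_{a'} .
\end{equation}

The matrix $J$ is the abelianized matrix of the Fox derivatives $\partial\tau(b)/\partial a$. For an element $h$ of the free group, the chain rule \cite{Fox} reads
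\[
\frac{\partial\tau(h)}{\partial a}=\sum_b\tau\Big(\frac{\partial h}{\partial b}\Big)\frac{\partial\tau(b)}{\partial a}.
\]
Taking $h=\tau^{-1}(a')$ shows that $J$ is invertible over the ring. Each letter of $h$ contributes one signed monomial to the column of index $a'$ of $J^{-1}$. So every column of $J^{-1}$ has norm at most $|\tau^{-1}|$. Moreover $\det J$ is a unit, hence a signed monomial. By Cramer's rule, $J_a\times J_{a'}$ is $\pm\det J$ times a column of $J^{-1}$. The vector \eqref{eq:boundary} thus has norm at most $4|\tau^{-1}|$.

\medskip
\noindent{\bf Step 4: proof of \eqref{eq:area}.}
Consider one of the sets $\pi(u)+W$ in \eqref{eq:cover}. Suppose it does not meet the projection of any edge of $\partial c_a$. Then $N_a$ is almost everywhere constant on it. Since it contains $\pi(u+F_b)$, this constant is at least $1$. The union of such sets thus has area at most $\int N_a=\alpha_a$.

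Suppose instead that it meets the projection of an edge $u'+I_{b'}$ of $\partial c_a$. This projection lies in $\pi(u')+W$, so $\pi(u)+W\subset\pi(u')+3W$. By Step~3,
\[
\area(R_a)\leq\alpha_a+4|\tau^{-1}|\cdot9\area(W)\leq\alpha_a+144\,C^2q(\tau).
\]
We obtain \eqref{eq:area} by letting $k$ tend to infinity along the sequence.

\medskip
\noindent{\bf Step 5: tiling and isomorphism.}
The vectors $\pi(e_a)$ are congruent modulo $\Lambda$. So $\Phi=f\bmod\Lambda$ intertwines $S$ with the translation. As the translation is minimal, $\Phi$ is onto and sends $\mu$ to the Haar measure. The compact tiles $R_a+z$, for $a\in\A$ and $z\in\Lambda$, therefore form a locally finite cover of $H$. By \eqref{eq:area}, we have $\sum_a\area(R_a)\leq1$. Hence the set $O$ of points lying in two tiles has area zero.

A point of a tile that is not in $O$ has a neighbourhood meeting no other tile, so it is an interior point. Thus the boundaries of the tiles have area zero. The set $f^{-1}(O)$ is $\mu$-null, so its complement is dense in $X$. Thus each $R_a$ is the closure of its interior.

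Finally, the orbit of almost every point $\xi$ of the torus avoids $O\bmod\Lambda$. If $\Phi(x)=\xi$, then $f(S^nx)\in R_{x_n}$ is a lift of the $n$-th point of this orbit, and this determines $x_n$ for every $n\in\ZZ$. So $\Phi$ is one-to-one almost everywhere.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:LR}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If almost every $X_s$ is linear, then (a) holds by Lemma~\ref{lem:IET}. Otherwise $\gamma<0$ by Proposition~\ref{prop:gamma}, and \eqref{eq:lyap} gives
\[
\lambda_2=-\lambda_1-\lambda_3\leq\gamma<0 .
\]
By integrability, $\log\|\sigma_k\|=o(k)$ almost surely. So the series $\sum_k\|\sigma_k\|\,q(\sigma_{[0,k)})$ converges, and $X_s$ is balanced by Lemma~\ref{lem:disc}. Choose $C$ such that $\disc(X_s)\leq C$ with positive probability. By ergodicity, for almost every $s$ we have $\disc(X^{(k)})\leq C$ for infinitely many $k$. Proposition~\ref{prop:coding} gives (b).
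\end{proof}

\begin{remark}
The proof shows that (b) holds as soon as $X_s$ is not linear with positive probability. For instance, a shift in which some right-infinite word has three left extensions is not linear, because some $\Q_m(w)$ then has three members in mutual contact. So (b) holds for every ergodic measure carried by the primitive sequences of Arnoux-Rauzy substitutions.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:LR}]
Write $X=X_s$ as in Lemma~\ref{lem:LR}. The matrices are positive, so $\mn{\sigma_{[0,k)}}\geq3^k$ and $\rho(\sigma_{[0,k)})\leq\|\sigma_{k-1}\|$ for $k\geq1$. By Proposition~\ref{prop:inverse}, the ratios $q(\sigma_{[0,k)})$ are bounded. By linear recurrence, each factor of length $n$ occurs in a word $\sigma_{[0,l)}(c)$ with $l=O(\log n)$. Lemma~\ref{lem:disc} now gives the first claim.

Let $\Omega$ be the orbit closure of $s$ under $\Sigma$. It is compact, and all its elements are primitive. Let $s'=(\sigma'_k)\in\Omega$. Since $\sigma'_k$ is proper, it determines $\L_2(X_{\Sigma^ks'})$. Hence $\sigma'_0,\dots,\sigma'_k$ determine $\L_n(X_{s'})$ for $n\leq3^k$. It follows that $X_{s'}$ is a limit of derived shifts $X^{(k)}$ of $X$. In particular it is dendric, and every ergodic measure on $\Omega$ is a dendric measure.

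Suppose that no $X_{s'}$ is of interval type. By Proposition~\ref{prop:gamma} and Lemma~\ref{lem:IET}, we have $\gamma<0$ for every ergodic measure on $\Omega$. We use the semi-uniform subadditive ergodic theorem \cite[Appendix~A]{Mor}. It states that, for a subadditive sequence of continuous functions $\phi_k$ on a compact metric system, $\lim\frac1k\max\phi_k$ equals the almost sure limit of $\phi_k/k$ for some ergodic measure. Applying it to $\phi_k(s')=\log q(\sigma'_{[0,k)})$, we find $C,c>0$ such that
\[
q(\sigma_{[j,j+k)})\leq Ce^{-ck}\qquad\text{for all }j,k\geq0.
\]
By Lemma~\ref{lem:disc}, the numbers $\disc(X^{(j)})$ are bounded. Proposition~\ref{prop:coding} applies.
\end{proof}

\section{Conclusion}

Consider a two-dimensional continued fraction algorithm with an ergodic, log-integrable invariant measure, carried by vectors with rationally independent coordinates. Suppose that it is realized by primitive sequences of invertible substitutions generating words of complexity $2n+1$ that are not of interval type. By Lemma~\ref{lem:AC} and Theorem~\ref{thm:main}, it converges exponentially and yields balanced natural codings almost everywhere. No estimate on its matrices is needed. Since a dendric shift that is balanced on letters is balanced on all factors \cite{BC}, every cylinder of these codings gives a bounded remainder set.

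Linear complexity alone would not be enough. The invertible substitution $1\mapsto2$, $2\mapsto311$, $3\mapsto31$ of \cite{BT} is primitive, so its shift has linear complexity. Its characteristic polynomial $x^3-x^2-2x+1$ has a root close to $-1.247$, so that $\lambda_1+\lambda_3<0$. Our theorems also do not cover the Arnoux-Rauzy-Poincar\'e words that have weak bispecial factors, since their extension graphs are not all connected. Lemma~\ref{lem:disc} and Proposition~\ref{prop:coding} do apply to these words, and reduce their study to an estimate on $q$.

On $d\geq4$ letters, outside the case of interval exchanges, Theorem~\ref{thm:lyap} gives $\lambda_2+\dots+\lambda_{d-1}<0$. This falls short of the Pisot condition, and we do not know a combinatorial characterization of the dendric measures that satisfy it.

\section{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem:AC}]
For $n\geq1$, let $Z_n$ be the space of real functions $z$ on $\L_n(X)$ such that $\sum_az(aw)=\sum_bz(wb)$ for all $w\in\L_{n-1}(X)$. It is the cycle space of a connected Rauzy graph, so its dimension is $p(n)-p(n-1)+1=d$. Summing over the last letter defines a linear map $Z_{n+1}\to Z_n$. The image of $Z_n$ in $Z_1=\RR^d$ is a rational subspace. It contains $\alpha$, so it equals $\RR^d$. All these maps are therefore injective.

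A cycle in $E_{1,1}(w)$, with alternating signs on its edges, would give a non-zero element of the kernel of $Z_{|w|+2}\to Z_{|w|+1}$. So every extension graph is a forest. If $c(w)$ is its number of components, then counting edges and vertices gives
\[
\sum_{w\in\L_n(X)}(1-c(w))=p(n+2)-2p(n+1)+p(n)=0 .
\]
Hence $c(w)=1$ for every $w$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:LR}]
Since $X$ is aperiodic and linearly recurrent, there is $K\geq1$ such that $|w|/K\leq|r|\leq K|w|$ for every return word $r$ to a non-empty factor $w$ \cite{DHS99}. In particular, each factor of length at least $(K+1)n$ contains all the factors of length $n$. Fix $x\in X$ and an integer $N\geq K(K+1)^2$. Let $W_0=X$ and, for $k\geq1$, let $W_k$ be the central cylinder of the points that agree with $x$ on $[-N^k,N^k)$. Let $w_k$ be its word.

Consider the words $y_0\cdots y_{n-1}$, where $y\in W_k$ and $n$ is the first return time of $y$ to $W_k$. They are the conjugates of the return words to $w_k$ by the first half of $w_k$. So they form a basis of the free group, and they define an invertible substitution $\tau_k$. We take $\tau_0$ to be the identity. Since $W_{k+1}\subset W_k$, we have $\tau_{k+1}=\tau_k\sigma_k$ for a substitution $\sigma_k$, which is invertible. The bounds on return words give $|\sigma_k(a)|\leq2K^2N$, so the $\sigma_k$ take finitely many values.

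Each word $\tau_{k+1}(a)$ has length at least $2N^{k+1}/K\geq2(K+1)^2N^k$. It therefore contains $rw_k$ for every return word $r$ to $w_k$, and the matrix of $\sigma_k$ is positive. Since $N\geq2K+1$, the word $w_{k+1}$ determines the words of $\tau_k(\A)$ read just before and just after a visit to $W_{k+1}$. So $\sigma_k$ is proper. Finally, the words $\sigma_{[k,l)}(a)$ are factors of the derived shift of $X$ with respect to $w_k$. By minimality, this derived shift equals $X^{(k)}$.
\end{proof}

\end{document}
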